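\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\MS}{\mathcal{MS}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\DM}{\mathcal{DM}}
\newcommand{\HZ}{H\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\uC}{\underline{\mathcal C}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\Prop}{\mathrm{Prop}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{The Slice Filtration without Homotopy Invariance}
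\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

For a quasi-compact quasi-separated (qcqs) scheme $S$, write $\MS(S)$ for the category of motivic spectra of Annala, Hoyois and Iwasa \cite{AHI1,AHI2}. It is built like the Morel--Voevodsky category $\SH(S)$, except that $\A^1$-invariance is weakened to excision for smooth blow-ups. It contains $\SH(S)$ as a full subcategory, and it also represents Hodge cohomology and the algebraic $K$-theory of singular schemes. Voevodsky's definition of the slice filtration \cite{Vo02} makes sense in $\MS(S)$. It attaches to every spectrum $E$ the cofibre sequences
\[
f_{q+1}E\longrightarrow f_qE\longrightarrow s_qE\qquad(q\in\Z).
\]

In $\SH$, Pelaez \cite{Pe} constructed pairings $s_pE\wedge s_qE'\to s_{p+q}(E\wedge E')$. He proved that slices are modules over the motivic Eilenberg--MacLane spectrum $\HZ$ when the base is a perfect field, and big motives when it has characteristic zero. These last statements use the computation of the zero slice of the sphere \cite{Vo04,Le} and the description of $\HZ$-modules in \cite{RO}. The pairings were made coherent in \cite{GRSO}. The zero slice of the sphere was computed over Dedekind domains in \cite{BHoy} and over all qcqs schemes in \cite{BEM}. Modules over it were identified with motives over Noetherian bases, with the residue characteristics inverted, in \cite{Zh}. All these results concern $\A^1$-invariant spectra.

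We remove the hypothesis of $\A^1$-invariance. Let $k$ be a field of characteristic zero. We prove the following (theorems \ref{thm.zero}, \ref{thm.modules}, \ref{thm.motives} and \ref{thm.cdh}).
\begin{enumerate}
\item The zero slice of the sphere spectrum in $\MS(k)$ is $\HZ$, and the inclusion $\SH(k)\subset\MS(k)$ commutes with all $f_q$ and $s_q$.
\item Let $S$ be any qcqs $k$-scheme and $\HZ_S$ the pullback of $\HZ$ to $\MS(S)$. Every slice of every object of $\MS(S)$ is an $\HZ_S$-module in a unique way.
\item The smash product induces coherent pairings $s_pE\otimes_{\HZ_S}s_qE'\to s_{p+q}(E\otimes E')$.
\item Every slice in $\MS(k)$ comes from a unique $\PP^1$-spectrum of complexes of sheaves with transfers, that is, from a big motive on which $\A^1$-invariance is not imposed.
\item Over any separated Noetherian base of finite dimension, in any characteristic, the computation of $s_0(\one)$ and statements (2) and (3) hold for $\PP^1$-spectra of cdh sheaves, again without $\A^1$-invariance.
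\end{enumerate}
By (1), these statements contain those of Pelaez over $k$. They are more general, because slices need not be $\A^1$-invariant (remark \ref{rmk.hodge}). Only (5) depends on recent preprints, namely \cite{BEM,BHop}. We do not prove (1)--(4) in positive or mixed characteristic; see remark \ref{rmk.limits}.

The argument has three parts.
\begin{enumerate}
\item We take \emph{proper} schemes, impose excision for abstract blow-ups, and invert $\PP^1$. In the resulting category we construct a Gysin map for the origin of the affine line.
\item We deduce that $\A^1$-invariance and Nisnevich excision hold automatically in this category (theorem \ref{thm.core}). By resolution of singularities, the sphere spectrum of $\MS(k)$ is then $\A^1$-invariant.
\item We use this to carry the known zero slice from $\SH$ to $\MS$, and to describe all $\HZ$-modules in $\MS(k)$.
\end{enumerate}

The closest earlier results that we know of are the following. Hoyois \cite{Ho24} identified the plus part of the \emph{rational} sphere in $\MS$ with rational motivic cohomology. In \cite{AHI2}, the part of $\SH$ generated by smooth projective schemes is recovered inside $\MS$ after passing to modules over the $\A^1$-localized sphere; we show that over $k$ this passage is unnecessary. Lemma \ref{lem.points} is the $\PP^1$-homotopy invariance of \cite{AHI1}, and we follow their idea of using elementary matrices. Gysin maps in $\MS$ are due to Tang \cite{Ta}. We need a separate construction because Zariski descent is not available to us at the outset. Deriving duality from a class on the diagonal is a standard method in the theory of the six operations \cite{Ay,Za}.

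Section \ref{sec.prelim} fixes notation and lists the results that we quote. Section \ref{sec.proper} carries out the first two parts, and section \ref{sec.slices} the third.

\section{Preliminaries}\label{sec.prelim}

We use $\infty$-categories. The smash product is written $\otimes$, its unit $\one$, and mapping spectra $\map$. Throughout, $k$ is a field of characteristic zero and $B$ is a separated Noetherian scheme of finite Krull dimension. The category of separated $B$-schemes of finite type is $\Sch_B$. In each category of presheaves or spectra below, $[X]$ is the object freely generated by a scheme $X$, and $P$ is the cofibre of $[\infty]\to[\PP^1]$.

An \emph{abstract blow-up square} is the cartesian square formed by a closed immersion $Z\to X$ and a proper map $X'\to X$ which is an isomorphism over $X\setminus Z$. A presheaf of spectra is \emph{excisive} for a class of squares if it vanishes on $\emptyset$ and takes these squares to pullbacks.

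\subsection{Formal Inversion}
Let $\cD$ be a stable presentably symmetric monoidal category and $P\in\cD$. We write $\cD[P^{-1}]$ for the formal inversion of \cite[\S2.1]{Ro}, and we use two of its properties.
\begin{itemize}
\item[(I1)] Suppose that $\cD$ is compactly generated, that $\one$ and $P$ are compact, and that compact objects are closed under $\otimes$. Then the objects $X\otimes P^m$, with $X\in\cD$ compact and $m\in\Z$, are compact generators of $\cD[P^{-1}]$.
\item[(I2)] If $\cD'$ is a $\cD$-algebra, then $\cD'[P^{-1}]=\cD'\otimes_{\cD}\cD[P^{-1}]$. Call a functor \emph{linear} if it preserves colimits and is a map of $\cD$-modules. Then linear functors, and adjunctions and cofibre sequences of linear functors, pass to the inversions. Inversion also commutes with monoidal localizations.
\end{itemize}

\subsection{Motivic Spectra}

\begin{defi}\label{def.ms}
Each of the following categories is obtained by inverting $P$ in a category of presheaves of spectra.
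\begin{enumerate}
\item For $S$ qcqs, $\MS(S)$ comes from presheaves on smooth finitely presented $S$-schemes which are excisive for Nisnevich squares and for blow-ups with smooth centre \cite{AHI2}.
\item $\MS_{\cdh}(B)$ comes from presheaves on $\Sch_B$ which are excisive for Nisnevich squares and abstract blow-up squares.
\item $\MS^{\tr}(k)$ is defined like $\MS_{\cdh}(k)$, using additive presheaves on the category of finite correspondences between objects of $\Sch_k$ (see \cite{SV} and \cite[\S9]{CD19}).
\end{enumerate}
An object $E$ is \emph{$\A^1$-invariant} if the presheaf $X\mapsto\map([X],E\otimes P^m)$ is $\A^1$-invariant for every $m\in\Z$.
\end{defi}

By (I1), the $\A^1$-invariant objects are closed under colimits. In $\MS(S)$ they form $\SH(S)$ \cite{AHI2}. In $\MS_{\cdh}(B)$ they form a category that we call $\SH_{\cdh}(B)$.

\begin{thm}[Voevodsky]\label{thm.res}
The functor $\MS(k)\to\MS_{\cdh}(k)$, $[X]\mapsto[X]$, is a symmetric monoidal equivalence. The canonical functor from Voevodsky's category $\DM(k)$ of big motives to the $\A^1$-invariant objects of $\MS^{\tr}(k)$ is an equivalence.
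\end{thm}
\begin{proof}
Both statements follow from resolution of singularities and hold before $P$ is inverted. For the first, see \cite[\S4]{Vo10} and \cite[\S3]{CHSW}. For the second, see \cite[\S4.1]{Vo00} and \cite[\S8]{CD15}.
\end{proof}

Let $\HZ\in\SH(k)$ be the commutative ring spectrum underlying the unit of $\DM(k)$.

\begin{thm}[Voevodsky \cite{Vo04}]\label{thm.voe}
The unit of $\HZ$ identifies $s_0(\one)$ with $\HZ$ in $\SH(k)$.
\end{thm}

The next three facts are needed only for theorem \ref{thm.cdh}. Let $\HZ^{\A^1}_S\in\SH(S)$ be Spitzweck's motivic cohomology spectrum, which is pulled back from $\operatorname{Spec}\Z$.

\begin{thm}\label{thm.quoted}\leavevmode
\begin{enumerate}
\item The unit identifies $s_0(\one)$ with $\HZ^{\A^1}_S$ in $\SH(S)$, for every qcqs scheme $S$.
\item There is a unital equivalence $MGL/(a_1,a_2,\dots)\simeq\HZ^{\A^1}_B$ in $\SH(B)$, where the $a_i\colon P^i\to MGL$ are generators of the Lazard ring.
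\item The symmetric monoidal, colimit preserving functor $\kappa\colon\SH(B)\to\SH_{\cdh}(B)$ satisfies $\map([X],\kappa E)\simeq\map_{\SH(X)}(\one,f^*E)$ for every $f\colon X\to B$ in $\Sch_B$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) combines \cite[theorem B.4]{BHoy} and \cite[corollary 9.7]{BEM}. Part (2) is the Hopkins--Morel isomorphism, proved in \cite{Ho15} in characteristic zero and in \cite{BHop} in general. Part (3) is the full faithfulness of $\kappa$ over the base $X$, a theorem of Cisinski and Khan \cite{Kh}.
\end{proof}

\section{Spectra Generated by Proper Schemes}\label{sec.proper}

In this section all schemes belong to $\Sch_B$, and ``excisive'' refers to abstract blow-up squares unless we say otherwise.

\subsection{The Proper Site}

\begin{defi}
Let $\Prop_S$ be the category of proper $S$-schemes. Let $\cA(S)$ be the category of excisive presheaves of spectra on $\Prop_S$, and put $\cC(S)=\cA(S)[P^{-1}]$. Using $\Sch_S$ in place of $\Prop_S$ gives $\uC(S)$. Using additive presheaves on finite correspondences over $S$ gives $\cC^{\tr}(S)$ and $\uC^{\tr}(S)$.
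\end{defi}

We write $F$ for the symmetric monoidal functors that add transfers. \emph{Every statement of this section holds both with and without transfers}, and we omit the superscript.

A map $f\colon S'\to S$ induces a symmetric monoidal functor $f^*\colon\cC(S)\to\cC(S')$. If $f$ is proper, then $f^*$ has a left adjoint $f_\sharp$, given by $[X]\mapsto[X]$. It satisfies base change and the projection formula, as one sees on representable presheaves and then by (I2). For $\uC$ the same holds for every $f$. These functors commute with $F$. For $E\in\cC(S)$ we put
\[
E(S')=\map_{\cC(S')}(\one,f^*E).
\]

All our presheaves vanish on $\emptyset$. A \emph{local equivalence} is a map of presheaves which becomes invertible in $\cA(S)$. Let $Y\in\Prop_S$ be integral. A \emph{modification} of $Y$ is a proper birational map $Y'\to Y$ with $Y'$ integral. The \emph{stalk} $G_Y$ of a presheaf $G$ is the filtered colimit of $G(Y')$ over all modifications.

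Let $K$ be the function field of $Y$, and let $X$ be proper over $S$. Taking closures of graphs shows that $[X]_Y=\Sigma^\infty X(K)_+$. With transfers, $[X]_Y$ is the group of zero-cycles on $X_K$. Indeed, a relative cycle over $Y'$ is determined by its generic fibre. Conversely, the closure of a closed point of $X_K$ becomes finite and flat over some modification \cite{RG}, and then it is a relative cycle.

\begin{lem}\label{lem.stalks}
A map of presheaves on $\Prop_S$ is a local equivalence if and only if it is an equivalence on all stalks.
\end{lem}
\begin{proof}
Stalks preserve colimits. By the formulas above, they take abstract blow-up squares to pushouts. Hence they invert local equivalences.

It remains to see that an excisive presheaf $G$ with zero stalks vanishes on every $Y$. We use induction on $\dim Y$. Excision for nilpotent immersions and closed covers reduces us to integral $Y$. A modification $Y'\to Y$ is an isomorphism away from closed subsets of $Y$ and $Y'$ of dimension less than $\dim Y$. By induction and excision, $G(Y)\simeq G(Y')$. Therefore $G(Y)\simeq G_Y=0$.
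\end{proof}

\begin{prop}\label{prop.loc}
Let $i\colon Z\to S$ be a closed immersion with open complement $j\colon U\to S$. The right adjoint $j_*$ of $j^*\colon\cC(S)\to\cC(U)$ is fully faithful and $\cC(S)$-linear, and there is a natural cofibre sequence
\[
[Z]\otimes E\longrightarrow E\longrightarrow j_*j^*E .
\]
The image of $j_*$ consists of the objects $E$ with $i^*E=0$. The functor $j_*$ commutes with base change and with $F$.
\end{prop}
\begin{proof}
By (I2) we may work in $\cA$. On presheaves we have $(j_*G)(X)=G(X_U)$. This functor preserves colimits and excisive presheaves. By Nagata's compactification theorem every proper $U$-scheme has the form $X_U$, so $j_*$ is conservative. For the same reason every modification of $Y_U$ extends to one of $Y$. Hence $(j_*G)_Y$ is $G_{Y_U}$ if $Y_U\neq\emptyset$, and is zero otherwise. By lemma \ref{lem.stalks}, $j_*$ preserves local equivalences.

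The sequence $[X_Z]\to[X]\to j_*[X_U]$ is a cofibre sequence on stalks. Taking colimits gives the cofibre sequence for all $E$. Next, $[Z]\otimes j_*G=i_\sharp i^*j_*G=0$, so $j_*G\to j_*j^*j_*G$ is an equivalence. As $j_*$ is conservative, the counit is an equivalence. The other claims follow from the formula $j_*j^*E\simeq([S]/[Z])\otimes E$.
\end{proof}

\begin{lem}\label{lem.big}
The functor $\iota\colon\cC(S)\to\uC(S)$, $[X]\mapsto[X]$, is fully faithful. Its right adjoint $\rho$ is $\cC(S)$-linear and commutes with $F$. For $E\in\cC(B)$ and $S\in\Sch_B$ we have $\map([S],\iota E)\simeq E(S)$.
\end{lem}
\begin{proof}
On presheaves, $\rho$ is restriction to $\Prop_S$. It preserves colimits and excisive presheaves. For $V\in\Sch_S$ we have
\[
\rho[V]=\operatorname{colim}_W\,[W],
\]
where $W$ runs through the closed subschemes of $V$ that are proper over $S$. This holds because a map from a proper $S$-scheme to $V$ lands in such a $W$, and so does the support of a finite correspondence.

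It follows that $\rho$ takes an abstract blow-up square over $V$ to the filtered colimit of its pullbacks to the $W$. So $\rho$ preserves local equivalences. The formula also shows that $\rho\iota\simeq\mathrm{id}$ and $F\rho\simeq\rho F$. If $X$ is proper, the subschemes $W\times_SX$ are cofinal in the system attached to $V\times_SX$, so $\rho$ is linear. All of this passes to spectra by (I2). Finally, if $f\colon S\to B$ is the structure map, then $[S]=f_\sharp\one$ and $f^*\iota=\iota f^*$. This gives the last claim.
\end{proof}

\subsection{Compact Supports}

Given $f\colon V\to S$, choose a factorization $f=pj$ with $j\colon V\to\overline V$ an open immersion and $p$ proper. Put $f_!=p_\sharp j_*$. For an open subscheme of $\A^1_S$ we always take $\overline V=\PP^1_S$. Proposition \ref{prop.loc} gives the following two properties.
\begin{itemize}
\item[(C1)] The functor $f_!$ is $\cC(S)$-linear and commutes with base change and with $F$.
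\item[(C2)] If $a$ is a section of $f$, then $f_!a_\sharp\simeq\mathrm{id}$. Indeed $(ja)_\sharp E$ vanishes on $\overline V\setminus V$, so it equals $j_*a_\sharp E$.
\end{itemize}

For $W\in\Sch_S$, define a presheaf of pointed sets $W^+=W^+_S$ on $\Prop_S$ as follows. A section over $Y$ is an open subscheme $Y^\circ\subset Y$ together with a proper $S$-map $Y^\circ\to W$. The base point is $Y^\circ=\emptyset$. This presheaf is covariant in $W$ for proper maps and contravariant for open immersions. We also write $W^+$ for its image in $\cC(S)$ and in $\cC^{\tr}(S)$.

\begin{lem}\label{lem.plus}\leavevmode
\begin{enumerate}
\item If $W$ is proper over $S$, then $W^+\simeq[W]$.
\item If $C\subset W$ is closed, then $C^+\to W^+\to(W\setminus C)^+$ is a cofibre sequence.
\item There is a natural equivalence $W_1^+\otimes W_2^+\simeq(W_1\times_SW_2)^+$.
\item For $f\colon V\to S$ and $W\in\Sch_V$ there is an equivalence $f_!W^+_V\simeq W^+_S$, natural for proper maps in $W$.
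\end{enumerate}
\end{lem}
\begin{proof}
It is enough to work without transfers. Let $Y$ be integral with function field $K$. We claim that the stalk of $W^+$ at $Y$ is $W(K)_+$. The graph of a section over a modification $Y'$ is closed in $Y'\times_SW$, so the section is determined by its generic point. Conversely, a $K$-point of $W$ extends to a map from some $Y'$ to a compactification of $W$, and we take for $Y^\circ$ the preimage of $W$. This proves the claim, and (1)--(3) follow from lemma \ref{lem.stalks}.

For (4), we have $j_*W^+_V=W^+_{\overline V}$ as presheaves. Forgetting the structure over $\overline V$ gives a natural map $W^+_{\overline V}\to p^*W^+_S$. Its adjoint $p_\sharp W^+_{\overline V}\to W^+_S$ is an equivalence for $W$ proper over $\overline V$ by (1). The general case follows from (2) by compactifying $W$.
\end{proof}

In particular $(\A^n)^+=P^n$, and $f_!f^*=P\otimes-$ for the projection $f\colon\A^1_S\to S$.

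\subsection{The Gysin Map}

A point $a\in\A^1(S)$ defines a map $e_a\colon\one\to(\A^1)^+=P$.

\begin{lem}[cf.\ \cite{AHI1}]\label{lem.points}
The maps $e_0$ and $e_1$ are zero in $\cC(S)$.
\end{lem}
\begin{proof}
The homotopy category of $\cC(S)$ is linear over the commutative ring $\pi_0\map(\one,\one)$. An automorphism of an invertible object is multiplication by a unit of this ring. Let $\tau$ be the unit by which $x\mapsto x+1$ acts on $P$, so that $e_1=\tau e_0$. Let $u$ be the unit by which $(x,y)\mapsto(x+y,y)$ acts on $(\A^2)^+$.

The inclusion of the line $y=a$ induces $P\otimes e_a$. The shear fixes the line $y=0$ pointwise and translates the line $y=1$ by $1$. Hence $ue_0=e_0$ and $ue_1=\tau e_1$. We get
\[
\tau e_1=ue_1=\tau ue_0=\tau e_0,
\]
and so $e_1=e_0$. Since $[\PP^1]\simeq\one\oplus P$, the sections $0$ and $1$ induce the same map $\one\to[\PP^1]$. Automorphisms of $\PP^1$ realize every permutation of $0,1,\infty$. Therefore all three sections induce the same map, and $e_0=e_1=0$.
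\end{proof}

\begin{prop}\label{prop.gysin}
Let $f\colon V=\A^1_B\to B$ be the projection and $\sigma$ the zero section. There is a map $g\colon\one\to\sigma_\sharp P$ in $\cC(V)$ such that $f_!g\colon P\to P$ is an equivalence.
\end{prop}
\begin{proof}
Let $L$ be the blow-up of the origin in the plane $\A^2_B$ with coordinates $(t,x)$. Let $L_0$, $L_1$, $L_\infty$ be the strict transforms of the lines $x=0$, $x=t$, $t=0$. They are disjoint. Write $\lambda_c\colon L_c^+\to L^+$ for the induced maps in $\cC(B)$.

We first find an equivalence $\theta\colon L_1^+\to L_\infty^+$ with $\lambda_1=\lambda_\infty\theta$. The scheme $L\setminus L_0$ is a plane with coordinates $(x,t/x)$, in which $L_\infty$ is the line $t/x=0$. So the composite $L_\infty^+\to L^+\to(L\setminus L_0)^+$ is $P\otimes e_0=0$, and $\lambda_\infty$ factors through $\lambda_0$. The automorphism $v(t,x)=(t+x,x)$ of $L$ fixes $L_0$ pointwise. Therefore $v\lambda_\infty=\lambda_\infty$. On the other hand, $v$ maps $L_\infty$ isomorphically onto $L_1$. We take for $\theta$ the map induced by the inverse of this isomorphism.

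Now view $L$ as a $V$-scheme by means of $t$. Then $L_\infty$ is an affine line over $\sigma(B)$, and $L_1\cong V$. Moreover $L\setminus L_\infty=\A^1_V$ with fibre coordinate $x/t$. Lemma \ref{lem.plus} gives an exact triangle in $\cC(V)$,
\[
\Sigma^{-1}P\xrightarrow{\ \partial\ }\sigma_\sharp P\longrightarrow L^+_V\longrightarrow P .
\]
The composite $\one=(L_1)^+_V\to L^+_V\to P$ is $e_1=0$. Hence the first of these two maps lifts to some $g_0\colon\one\to\sigma_\sharp P$.

Applying $f_!$ and lemma \ref{lem.plus}(4), we get $\lambda_\infty\circ f_!g_0=\lambda_1=\lambda_\infty\theta$. Thus $f_!g_0-\theta=f_!(\partial)\circ h$ for some $h\colon f_!f^*\one\to f_!f^*\Sigma^{-1}P$. The functor $f_!f^*=P\otimes-$ is an equivalence of categories, so $h=f_!f^*h'$ for some $h'\colon\one\to\Sigma^{-1}P$. The map $g=g_0-\partial\circ f^*h'$ satisfies $f_!g=\theta$.
\end{proof}

Fix such a map $g$. Let $\varphi\colon W\to\A^1_B$ be a function with zero scheme $N\subset W$. By base change we obtain a map
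\[
\varphi^*g\colon\one\longrightarrow[N]\otimes P\qquad\text{in }\cC(W).
\]

\begin{rmk}\label{rmk.affine}
Let $f\colon\A^1_S\to S$ be the projection and $\varphi=ux+b$, where $u$ is a unit on $S$ and $b$ is a function on $S$. Then $f_!(\varphi^*g)$ is an equivalence. This follows from (C1), because $x\mapsto ux+b$ extends to an automorphism of $\PP^1_S$.
\end{rmk}

\subsection{Homotopy Invariance and Nisnevich Excision}

\begin{prop}\label{prop.dual}
Let $f\colon V=\A^1_S\to S$ be the projection. For every $G\in\cC(V)$, the map
\[
\alpha\colon\map_{\cC(V)}(\one,G)\longrightarrow\map_{\cC(S)}(P,f_!G),\qquad\gamma\mapsto f_!\gamma,
\]
is an equivalence. Consequently $E(S)\simeq E(\A^1_S)$ for every $E\in\cC(S)$.
\end{prop}
\begin{proof}
Let $q_1,q_2\colon V\times_SV\to V$ be the projections and $\Delta$ the diagonal. Put $\delta=(x_1-x_2)^*g\colon\one\to\Delta_\sharp P$. By remark \ref{rmk.affine}, both $q_{1!}\delta$ and $q_{2!}\delta$ are equivalences. Define a natural map
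\[
c_G\colon f^*f_!G\simeq q_{2!}q_1^*G\xrightarrow{\ \delta\ }q_{2!}(\Delta_\sharp P\otimes q_1^*G)\simeq P\otimes G .
\]
Then $c_\one=q_{2!}\delta$ is an equivalence.

We have $f_!q_{2!}\simeq f_!q_{1!}$, since both functors are the one defined by the compactification $\PP^1_S\times_S\PP^1_S$ of $V\times_SV$. By the linearity of $q_{1!}$, the map $f_!c_G$ is therefore isomorphic to $f_!(q_{1!}\delta\otimes G)$. So $f_!c_G$ is an equivalence for every $G$.

For $\phi\colon P\to f_!G$ put $\beta(\phi)=c_G\circ f^*\phi\colon P\to P\otimes G$. By naturality, $\beta\alpha(\gamma)=(P\otimes\gamma)\circ c_\one$. Hence $\beta\alpha$ is bijective on homotopy classes. We also have $f_!\beta(\phi)=f_!c_G\circ(P\otimes\phi)$, so $\beta$ is injective. It follows that $\alpha$ is bijective on homotopy classes. Replacing $G$ by its shifts proves the first claim.

For $G=f^*E$, the composite of $E(S)\to E(V)$ with $\alpha$ is given by tensoring with $P$. It is an equivalence, which proves the second claim.
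\end{proof}

Let $W\subset\A^1_S$ be open, with structure map $w$, and let $\varphi$ be a function on $W$ with zero scheme $N$. Restriction from $\A^1_S$ to $W$ gives a map $P\to w_!\one$. We compose it with $w_!(\varphi^*g)\colon w_!\one\to w_![N]\otimes P$ and cancel $P$. The result is a map
\[
\eta(W,\varphi)\colon\one\longrightarrow w_![N]\qquad\text{in }\cC(S).
\]
It is compatible with base change in $S$ and with restriction to open subschemes of $W$.

\begin{lem}\label{lem.degree}
If $N\to S$ is an isomorphism, then $\eta(W,\varphi)$ is an equivalence.
\end{lem}
\begin{proof}
Let $N$ be the section $x=a$. Then $\varphi=(x-a)\psi(x)$ for a unit $\psi$ on $W$. Over the base $\A^1_S$, with coordinate $r$, consider
\[
\widetilde W=\{(x,r): a+r(x-a)\in W\},\qquad
\widetilde\varphi=(x-a)\,\psi\bigl(a+r(x-a)\bigr).
\]
The zero scheme of $\widetilde\varphi$ is again the section $x=a$. By (C2), $\eta(\widetilde W,\widetilde\varphi)$ is an endomorphism of $\one$ in $\cC(\A^1_S)$. By proposition \ref{prop.dual} it is pulled back from $S$. Its restriction to $r=0$ is $\eta(\A^1_S,\psi(a)(x-a))$, which is an equivalence by remark \ref{rmk.affine}. Hence its restriction to $r=1$, which is $\eta(W,\varphi)$, is an equivalence too.
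\end{proof}

\begin{prop}\label{prop.nis}
Let $\pi\colon V\to S$ be \'etale, and let $Z\subset S$ be a closed subscheme over which $\pi$ is an isomorphism. For every $E\in\cC(S)$, the square formed by $E(S)$, $E(S\setminus Z)$, $E(V)$ and $E(V\setminus Z)$ is a pullback.
\end{prop}
\begin{proof}
Put $G=[Z]\otimes E$. By proposition \ref{prop.loc}, we have to show that $\pi^*\colon G(S)\to G(V)$ is an equivalence.

If $\pi$ is an open immersion, then $G$ vanishes on $S\setminus V$. So $G\simeq\pi_*\pi^*G$, and the claim holds. This gives Mayer--Vietoris sequences for open covers. In the general case we may therefore work Zariski locally on $S$, and replace $V$ by an open neighbourhood of $Z$. By the local structure of \'etale maps, we may assume that $V$ is the zero scheme of a function $\varphi$ on an open subscheme $W\subset\A^1_S$.

Let $n\colon V\to W$ be the inclusion, and write $\pi_!$ for $w_!n_\sharp$. This functor satisfies (C1) and (C2). Put $\eta=\eta(W,\varphi)\colon\one\to\pi_!\one$. We have $V\times_SV=\Delta\sqcup R$, where $\Delta$ is the diagonal and $R$ has no points over $Z$. Let $q_1,q_2$ be the projections. Then
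\[
\pi^*\pi_!\one\simeq q_{2!}([\Delta]\oplus[R])\simeq\one\oplus q_{2!}[R].
\]
The first component $\eta_\Delta$ of $\pi^*\eta$ is $\eta(W_V\setminus R,\varphi)$. It is an equivalence by lemma \ref{lem.degree}. Restricting from $V$ to $Z$, we see that $\eta$ is an equivalence over $Z$. Hence $\eta\otimes G$ is an equivalence.

For $\gamma\colon\one\to\pi^*G$, define $T(\gamma)=\pi_!\gamma\circ\eta\colon\one\to\pi_!\one\otimes G$. If $\gamma=\pi^*\gamma'$, then $T(\gamma)=(\eta\otimes G)\circ\gamma'$. So $T\circ\pi^*$ is bijective on homotopy classes.

It remains to check that $T$ is injective. By base change, $\pi^*T(\gamma)=q_{2!}(q_1^*\gamma)\circ\pi^*\eta$. The target $q_1^*\pi^*G$ of $q_1^*\gamma$ vanishes on $R$. Hence $q_1^*\gamma$ is the projection $\one\to[\Delta]$ followed by $\Delta_\sharp\gamma$. By (C2) we get $\pi^*T(\gamma)=\gamma\circ\eta_\Delta$, so $T$ is injective. Thus $\pi^*$ is bijective on homotopy classes. The same applies to the shifts of $E$.
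\end{proof}

\begin{thm}\label{thm.core}
Let $E\in\uC(B)$ belong to the localizing subcategory generated by the objects $[X]\otimes P^m$, with $X$ proper over $B$ and $m\in\Z$. Then for every $m$ the presheaf $S\mapsto\map([S],E\otimes P^m)$ is $\A^1$-invariant and excisive for Nisnevich squares. In particular, the objects $[X]\otimes P^m$ of $\MS_{\cdh}(B)$ and of $\MS^{\tr}(k)$ are $\A^1$-invariant whenever $X$ is proper.
\end{thm}
\begin{proof}
By lemma \ref{lem.big}, this localizing subcategory is the image of $\iota$. The first claim then follows from the same lemma and propositions \ref{prop.dual} and \ref{prop.nis}. By (I2), $\MS_{\cdh}(B)$ and $\MS^{\tr}(k)$ are the localizations of $\uC(B)$ and $\uC^{\tr}(k)$ at the twists of Nisnevich squares. For $X$ proper, the objects $[X]\otimes P^m$ are already local, so localization does not change them.
\end{proof}

\section{The Slice Filtration}\label{sec.slices}

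Let $\cD$ be one of $\SH(S)$, $\MS(S)$ and $\MS_{\cdh}(B)$. Write $\cD(q)$ for the localizing subcategory generated by all objects $[X]\otimes P^q$, where $X$ runs through the schemes used to define $\cD$. Then $\cD(q+1)\subset\cD(q)$ and $\cD(p)\otimes\cD(q)\subset\cD(p+q)$. The functor $f_q$ is the colocalization onto $\cD(q)$, and $s_q$ is the cofibre of $f_{q+1}\to f_q$. A \emph{$q$-slice} is an object of $\cD(q)$ which is right orthogonal to $\cD(q+1)$.

\subsection{Comparison with the Homotopy Invariant Filtration}

\begin{prop}\label{prop.compare}
The sphere spectrum of $\MS(k)$ is $\A^1$-invariant. The subcategory $\SH(k)\subset\MS(k)$ is the image of $\iota\colon\cC(k)\to\uC(k)$, and its inclusion commutes with $f_q$ and $s_q$ for all $q$.
\end{prop}
\begin{proof}
Let $X$ be smooth and projective over $k$. By theorems \ref{thm.res} and \ref{thm.core}, the object $[X]\otimes P^q$ of $\MS(k)$ is $\A^1$-invariant. It therefore coincides with the object of the same name in $\SH(k)$. This applies in particular to the sphere.

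For fixed $q$, these objects generate $\SH(k)(q)$. To see this, use induction on the dimension of a smooth variety $U$. By Hironaka's theorem, $U$ is birational to a smooth projective variety. By homotopy purity \cite{MV}, the cofibre of a dense open immersion of smooth varieties is a finite extension of objects $[Y]\otimes P^c$, with $c\geq1$ and $Y$ smooth of smaller dimension. This gives the induction step.

The inclusion $\SH(k)\subset\MS(k)$ preserves colimits. Hence $\SH(k)(q)\subset\MS(k)(q)$, and $\SH(k)$ lies in the image of $\iota$. The reverse containment is theorem \ref{thm.core}.

Finally, let $E\in\SH(k)$, and form $f_qE\to E$ in $\SH(k)$. The source lies in $\MS(k)(q)$. The cofibre is right orthogonal to $\MS(k)(q)$, because $\A^1$-localization maps $\MS(k)(q)$ into $\SH(k)(q)$. So this map is also the colocalization in $\MS(k)$.
\end{proof}

\subsection{Products and Modules}

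The next proposition is formal. For $\SH$ it is the substance of \cite{Pe} and \cite{GRSO}.

\begin{prop}\label{prop.mult}
Let $A$ be a commutative algebra in $\cD$ whose unit $\one\to A$ has cofibre in $\cD(1)$.
\begin{enumerate}
\item The forgetful functor is an equivalence from the category of $A$-modules whose underlying object is a $q$-slice to the category of $q$-slices.
\item The functor $E\mapsto(f_qE)_q$ to filtered objects is lax symmetric monoidal. Its associated graded $E\mapsto(s_qE)_q$ lifts to a lax symmetric monoidal functor to graded $A$-modules.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal G$ be the symmetric monoidal category of graded objects $(E_q)$ with $E_q\in\cD(q)$. The objects with $E_q\in\cD(q+1)$ for all $q$ form a tensor ideal. So the localization $s\colon\mathcal G\to\mathcal S$ that kills this ideal is symmetric monoidal. Here $\mathcal S$ consists of the objects for which each $E_q$ is a $q$-slice. Place $A$ in degree zero. By hypothesis $sA$ is the unit of $\mathcal S$. The $A$-modules in $\mathcal G$ whose underlying object lies in $\mathcal S$ therefore form the symmetric monoidal category $\Mod_{sA}(\mathcal S)\simeq\mathcal S$. This proves (1). It also gives a lax symmetric monoidal functor from $\mathcal S$ to graded $A$-modules.

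The functor $E\mapsto(f_qE)_q$ is right adjoint to the colimit functor on those filtered objects whose $q$-th term lies in $\cD(q)$. That colimit functor is symmetric monoidal, so its right adjoint is lax symmetric monoidal. Passing to the associated graded is symmetric monoidal, and on slice towers it takes values in $\mathcal S$. This proves (2).
\end{proof}

We now extend the theorem of R\"ondigs and {\O}stv{\ae}r \cite{RO} from $\SH(k)$ to $\MS(k)$. Their proof uses that smooth projective varieties generate $\SH(k)$, which is false for $\MS(k)$ by remark \ref{rmk.hodge}. We use proposition \ref{prop.dual} instead.

\begin{thm}\label{thm.transfers}
Forgetting transfers induces a symmetric monoidal equivalence
\[
\MS^{\tr}(k)\simeq\Mod_{\HZ}(\MS(k)).
\]
\end{thm}
\begin{proof}
Let $U$ be the right adjoint of $F\colon\uC(k)\to\uC^{\tr}(k)$, and put $A=U(\one)$. By theorem \ref{thm.core}, the unit of $\uC^{\tr}(k)$ is Nisnevich local and $\A^1$-invariant. By theorem \ref{thm.res} it is the unit of $\DM(k)$, and so $A=\HZ$. By proposition \ref{prop.compare}, $A=\iota A_k$ for some $A_k\in\cC(k)$. As $\iota$ is fully faithful, the counit $FA\to\one$ comes from a map $\epsilon\colon FA_k\to\one$. Write $A_S$ for the pullback of $A_k$ to $S\in\Sch_k$.

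For $G\in\cC(S)$ consider the map
\[
\theta_G\colon\map_{\cC(S)}(\one,A_S\otimes G)\longrightarrow\map_{\cC^{\tr}(S)}(\one,FG),
\qquad\gamma\mapsto(\epsilon\otimes FG)\circ F\gamma .
\]
Call $G$ \emph{good} if $\theta_{G\otimes P^m}$ is an equivalence for all $m$. By (I1), the good objects form a localizing subcategory of $\cC(S)$. We show that all objects are good.

The unit is good for every $S$, by lemma \ref{lem.big} and the definition of $A$. For an open immersion $j$, the object $j_*\one$ is then good, because $j_*$ is linear and commutes with $F$. By proposition \ref{prop.loc}, $[C]$ is good for every closed subscheme $C\subset S$. Next let $f\colon\A^1_S\to S$ be the projection. By (C1) and proposition \ref{prop.dual}, applied with and without transfers, the map $\theta_G$ is isomorphic to $\theta_{P^{-1}\otimes f_!G}$. So $f_!$ preserves good objects. By lemma \ref{lem.plus}, $W^+_S$ is therefore good whenever $W$ is locally closed in some $\A^n_S$. Every proper $S$-scheme has a finite stratification by such schemes. Hence all objects are good.

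Now let $G\in\uC(k)$, with pullback $G_S\in\uC(S)$. Applying $\map([S],-)$ to the projection map $A\otimes G\to UFG$ gives the map $\theta_{\rho G_S}$, because $\rho$ is linear and commutes with $F$ (lemma \ref{lem.big}). The same holds for the twists of $G$. So the projection map is an equivalence.

It follows that the functor $\Mod_A(\uC(k))\to\uC^{\tr}(k)$ induced by $F$ is fully faithful on free modules. It preserves colimits, and it takes the compact generators $A\otimes[X]\otimes P^m$ to a set of compact generators. Hence it is a symmetric monoidal equivalence. To finish, restrict it to the objects whose underlying spectrum is Nisnevich local.
\end{proof}

\subsection{Applications}

\begin{thm}\label{thm.zero}
The unit of $\HZ$ identifies $s_0(\one)$ with $\HZ$ in $\MS(k)$. For $E\in\SH(k)$, the slice towers of $E$ in $\SH(k)$ and in $\MS(k)$ coincide.
\end{thm}
\begin{proof}
Combine proposition \ref{prop.compare} with theorem \ref{thm.voe}.
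\end{proof}

\begin{thm}\label{thm.modules}
Let $f\colon S\to\operatorname{Spec}k$ be a qcqs $k$-scheme, and put $\HZ_S=f^*\HZ\in\MS(S)$.
\begin{enumerate}
\item For every $E\in\MS(S)$ and $q\in\Z$, the slice $s_qE$ has a structure of $\HZ_S$-module, unique up to a contractible space of choices.
\item The functor $E\mapsto(s_qE)_q$ from $\MS(S)$ to graded $\HZ_S$-modules is lax symmetric monoidal. In particular, there are natural pairings
\[
s_pE\otimes_{\HZ_S}s_qE'\longrightarrow s_{p+q}(E\otimes E'),
\]
compatible with pairings of the slice towers. The slices of a commutative ring spectrum form a graded commutative $\HZ_S$-algebra, and the slices of a module over that ring spectrum form a graded module over this algebra.
\item We have $s_0(\one)\simeq s_0(\HZ_S)$. If $S$ is smooth over $k$, then $s_0(\one)\simeq\HZ_S$.
\end{enumerate}
\end{thm}
\begin{proof}
By theorem \ref{thm.zero}, the cofibre of $\one\to\HZ$ lies in $\MS(k)(1)$. The functor $f^*$ maps this subcategory into $\MS(S)(1)$. So proposition \ref{prop.mult} applies to $\HZ_S$ and gives (1) and (2). The first part of (3) follows as well.

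If $f$ is smooth, then $f^*$ has a left adjoint which maps $\MS(S)(1)$ into $\MS(k)(1)$. Hence $\HZ_S$ is right orthogonal to $\MS(S)(1)$, and it equals its own zero slice.
\end{proof}

\begin{thm}\label{thm.motives}
For every $E\in\MS(k)$ and $q\in\Z$, the slice $s_qE$ lifts uniquely to $\MS^{\tr}(k)$. These lifts form a lax symmetric monoidal functor to graded objects of $\MS^{\tr}(k)$. If $E$ is $\A^1$-invariant, they lie in $\DM(k)$.
\end{thm}
\begin{proof}
The first two claims follow from theorems \ref{thm.transfers} and \ref{thm.modules}. The last follows from theorems \ref{thm.zero} and \ref{thm.res}.
\end{proof}

\begin{rmk}\label{rmk.hodge}
The category $\MS^{\tr}(k)$ cannot be replaced by $\DM(k)$ in general. Let $E\in\MS(k)$ represent Hodge cohomology, so that $\map([X],E\otimes P^n)=R\Gamma(X,\Omega^n)[n]$. This vanishes for $n<0$. Hence $f_1E=0$ and $s_0E=f_0E$. It follows that $\map([X],s_0E)=R\Gamma(X,\mathcal O)$, which is not $\A^1$-invariant.
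\end{rmk}

\begin{thm}\label{thm.cdh}
Let $B$ be any separated Noetherian scheme of finite Krull dimension, and put $\HZ^{\cdh}_B=\kappa(\HZ^{\A^1}_B)$. Then $s_0(\one)\simeq\HZ^{\cdh}_B$ in $\MS_{\cdh}(B)$. Every slice in $\MS_{\cdh}(B)$ is an $\HZ^{\cdh}_B$-module in a unique way, and $E\mapsto(s_qE)_q$ is a lax symmetric monoidal functor to graded $\HZ^{\cdh}_B$-modules.
\end{thm}
\begin{proof}
Let $\mathcal T\subset\SH(B)$ be the localizing subcategory generated by the $P^n$ with $n\geq1$. The Schubert stratifications of the Grassmannians, together with homotopy purity, show that the cofibre of $\one\to MGL$ lies in $\mathcal T$. Each $a_i$ has positive weight, so the cofibre of $MGL\to MGL/(a_1,a_2,\dots)$ lies in $\mathcal T$ as well. By theorem \ref{thm.quoted}(2), the same is true of the cofibre of $\one\to\HZ^{\A^1}_B$.

Regarded as a functor to $\MS_{\cdh}(B)$, the functor $\kappa$ is lax symmetric monoidal and preserves colimits. By theorem \ref{thm.core}, it takes $P^n$ to $P^n$ for all $n\geq0$. Hence $\HZ^{\cdh}_B$ is a commutative algebra in $\MS_{\cdh}(B)$ whose unit has cofibre in $\MS_{\cdh}(B)(1)$.

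By parts (3) and (1) of theorem \ref{thm.quoted}, for every $X\in\Sch_B$ we have
\[
\map([X]\otimes P,\HZ^{\cdh}_B)\simeq\map_{\SH(X)}(P,\HZ^{\A^1}_X)=0 .
\]
So $\HZ^{\cdh}_B$ is the zero slice of $\one$. The other claims follow from proposition \ref{prop.mult}.
\end{proof}

\begin{rmk}\label{rmk.limits}
One would like to identify $s_0(\one)$ in $\MS(S)$ with non-$\A^1$-invariant motivic cohomology for every qcqs scheme $S$. We fall short of this in two ways. First, we pass from $\MS_{\cdh}$ to $\MS$ by resolution of singularities, so outside characteristic zero we obtain only theorem \ref{thm.cdh}. Second, for a singular $k$-scheme $S$ we show that all slices are $\HZ_S$-modules, but we do not show that $\HZ_S$ is itself a zero slice.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AHI1} T.~Annala, M.~Hoyois, and R.~Iwasa. Algebraic cobordism and a Conner--Floyd isomorphism for algebraic $K$-theory. {\em J. Amer. Math. Soc.}, 38:243--289, 2025.

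\bibitem{AHI2} T.~Annala, M.~Hoyois, and R.~Iwasa. Atiyah duality for motivic spectra. arXiv:2403.01561.

\bibitem{Ay} J.~Ayoub. Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique, I. {\em Ast\'erisque}, 314, 2007.

\bibitem{BEM} T.~Bachmann, E.~Elmanto, and M.~Morrow. $\A^1$-invariant motivic cohomology of schemes. arXiv:2508.09915.

\bibitem{BHop} T.~Bachmann and M.~J. Hopkins. Motivic Eilenberg--Mac Lane spaces at the characteristic. arXiv:2611.02320.

\bibitem{BHoy} T.~Bachmann and M.~Hoyois. Norms in motivic homotopy theory. {\em Ast\'erisque}, 425, 2021.

\bibitem{CD15} D.-C. Cisinski and F.~D\'eglise. Integral mixed motives in equal characteristic. {\em Doc. Math.}, extra volume for A.~S. Merkurjev, 145--194, 2015.

\bibitem{CD19} D.-C. Cisinski and F.~D\'eglise. {\em Triangulated categories of mixed motives}. Springer, 2019.

\bibitem{CHSW} G.~Corti\~nas, C.~Haesemeyer, M.~Schlichting, and C.~Weibel. Cyclic homology, cdh-cohomology and negative $K$-theory. {\em Ann. of Math. (2)}, 167:549--573, 2008.

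\bibitem{GRSO} J.~J. Guti\'errez, O.~R\"ondigs, M.~Spitzweck, and P.~A. {\O}stv{\ae}r. Motivic slices and coloured operads. {\em J. Topol.}, 5:727--755, 2012.

\bibitem{Ho15} M.~Hoyois. From algebraic cobordism to motivic cohomology. {\em J. Reine Angew. Math.}, 702:173--226, 2015.

\bibitem{Ho24} M.~Hoyois. Remarks on the motivic sphere without $\A^1$-invariance. Preprint, 2024.

\bibitem{Kh} A.~A. Khan. The cdh-local motivic homotopy category. {\em J. Pure Appl. Algebra}, 228, 2024.

\bibitem{Le} M.~Levine. The homotopy coniveau tower. {\em J. Topol.}, 1:217--267, 2008.

\bibitem{MV} F.~Morel and V.~Voevodsky. $\A^1$-homotopy theory of schemes. {\em Publ. Math. IH\'ES}, 90:45--143, 1999.

\bibitem{Pe} P.~Pelaez. Multiplicative properties of the slice filtration. {\em Ast\'erisque}, 335, 2011. arXiv:0806.1704.

\bibitem{RG} M.~Raynaud and L.~Gruson. Crit\`eres de platitude et de projectivit\'e. {\em Invent. Math.}, 13:1--89, 1971.

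\bibitem{Ro} M.~Robalo. $K$-theory and the bridge from motives to noncommutative motives. {\em Adv. Math.}, 269:399--550, 2015.

\bibitem{RO} O.~R\"ondigs and P.~A. {\O}stv{\ae}r. Modules over motivic cohomology. {\em Adv. Math.}, 219:689--727, 2008.

\bibitem{SV} A.~Suslin and V.~Voevodsky. Relative cycles and Chow sheaves. In {\em Cycles, transfers, and motivic homology theories}, Ann. of Math. Stud. 143, pages 10--86. Princeton Univ. Press, 2000.

\bibitem{Ta} L.~Tang. The $\PP^1$-motivic Gysin map. Preprint.

\bibitem{Vo00} V.~Voevodsky. Triangulated categories of motives over a field. In {\em Cycles, transfers, and motivic homology theories}, Ann. of Math. Stud. 143, pages 188--238. Princeton Univ. Press, 2000.

\bibitem{Vo02} V.~Voevodsky. Open problems in the motivic stable homotopy theory, I. In {\em Motives, polylogarithms and Hodge theory, Part I}, pages 3--34. Int. Press, 2002.

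\bibitem{Vo04} V.~Voevodsky. On the zero slice of the sphere spectrum. {\em Proc. Steklov Inst. Math.}, 246:93--102, 2004.

\bibitem{Vo10} V.~Voevodsky. Unstable motivic homotopy categories in Nisnevich and cdh-topologies. {\em J. Pure Appl. Algebra}, 214:1399--1406, 2010.

\bibitem{Za} B.~Zavyalov. Poincar\'e duality in abstract 6-functor formalisms. arXiv:2301.03821.

\bibitem{Zh} B.~Zhang. Voevodsky's motives and zeroth slice of motivic sphere. arXiv:2610.34898.

\end{thebibliography}

\end{document}
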